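# The Bogoliubov Theory of a BEC in Particle Representation at Large Depletion

Claude

*Autonomous unpublished manuscript*

**Abstract.** In particle representation the Bogoliubov vacuum of $N$ atoms consists of $N/2$ identical pairs. We compare it with the exact ground state of a gas with a smooth interaction of positive type in a periodic box, when the number of depleted atoms is $dN\lesssim N^{1-\varepsilon}$. Generically the two states approach each other if and only if $dN=o(N^{1/3})$, and we find their limiting overlap. The same Bogoliubov modes also define a Jastrow state. We prove that its distance from the exact ground state is at most $N^{o(1)}[(1+dN)/N]^{1/2}$ in the whole range, for even and odd $N$ and for inhomogeneous condensates. This range includes a fixed interaction with no mean-field scaling.

## I. Introduction

A single image of a Bose-Einstein condensate (BEC) samples the joint probability density of all its atoms. To predict such images one needs the $N$-particle wavefunction. Starting from the number-conserving Bogoliubov theory [1], Dziarmaga and Sacha [2] showed that for even $N$ the quasiparticle vacuum is

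$$
|0_b:N\rangle\propto(\hat d^\dagger)^{N/2}|0\rangle,\qquad 
\hat d^\dagger=\hat a_0^{\dagger2}+\sum_{k>0}\lambda_k\hat a_k^{\dagger2}. \tag{1}
$$

This form had been proposed by Leggett [3]. Reference [2] obtained the $\lambda_k$ and the corresponding modes from a matrix $Z$ built out of the Bogoliubov modes. States of this form have since been used variationally [4].

The derivation of (1) assumes only that the depletion $dN$ is a small fraction of $N$. However, in a triple well its numerical overlap with the exact ground state deteriorates when $N$ grows at small fixed $dN/N$ [5]. That work left open how general the failure is.

Rigorous approximations of the wavefunction concern bounded $dN$. In the mean-field regime the Bogoliubov spectrum was derived in [6], norm convergence of eigenstates in [7], and corrections to all orders in [8]. The Gross-Pitaevskii regime was treated in [9], and the spectrum in slowly growing boxes in [10]. To our knowledge no norm approximation has been proved throughout a range $dN\le N^{1-\varepsilon}$.

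In this paper we prove such an approximation (Theorem 1) and construct the quasiparticle states above it (Theorem 2). We also show that (1) generically breaks down at $dN\sim N^{1/3}$, and we calculate how (Theorem 3).

The state that replaces (1) is not new. It is the wavefunction of Bijl, Jastrow, and Bogoliubov and Zubarev [11], and its excitations are of Feynman's type [12]. Its good accuracy on a lattice has been observed numerically [13], and Jastrow factors are used for rigorous upper bounds on the energy [14]. Our contribution is the comparison with the exact ground state in norm. One step adapts the Bochner method for Poincaré inequalities of Gibbs measures [15]. In return for the much stronger coupling, we assume smoother interactions than Refs. [7–9].

Section II sets up the Bogoliubov theory at strong coupling. Section III constructs the ground state and its excitations, and Section IV finds the range of validity of (1). Section V gives an example in closed form, and Section VI concludes.

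## II. Bogoliubov theory at strong coupling

We consider $N$ bosons on $(\mathbb R/2\pi\mathbb Z)^d$, in any dimension $d$, with

$$
H=\sum_i\left[-\nabla_i^2+V(x_i)\right]+\frac gN\sum_{i<j}w(x_i-x_j). \tag{2}
$$

The function $w$ is smooth, real, even and not constant, and its Fourier coefficients are nonnegative. The mean-field regime is $g=O(1)$, and an unscaled interaction is $g=N$. We fix $0<\varepsilon<1$ and assume

$$
0\le g\le N^{2-2\varepsilon},\qquad \kappa\equiv\frac{1+\sqrt g}{N}\le 2N^{-\varepsilon}. \tag{3}
$$

Throughout, $N$ is large. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le C_aN^aY$ for every $a>0$. A quantity is *negligible* if it is $O(N^{-p})$ for every $p$. Constants never depend on $N$ or $g$.

**Bogoliubov modes. —** Fix a smooth, normalized condensate wavefunction $\phi_0>0$. Put $\rho=\phi_0^2$ and $\rho(f)=\int f\rho\,dx$. We divide all wavefunctions by $\phi_0$ in each variable. The one-body space is then $L^2(\rho\,dx)$, with $(f,f')=\rho(ff')$, and kernels are taken with respect to $\rho\,dx$. The condensate is the constant function $1$. Let $P$ project on it and let $Q=1-P$.

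Define

$$
h=-\rho^{-1}\nabla\cdot\rho\nabla,\qquad \bar w=QwQ\ge0,
$$

and let $\omega_*$ be the lowest nonzero eigenvalue of $h$. On the range of $Q$ we set

$$
1+2u=h^{-1/2}\left(h^2+2g\,h^{1/2}\bar w\,h^{1/2}\right)^{1/2}h^{-1/2}, \tag{4}
$$

and we put $uP=0$. Then

$$
(1+2u)\,h\,(1+2u)=h+2g\bar w. \tag{5}
$$

Let $(1+2u)hf_m=\omega_mf_m$, with $(f_m,hf_{m'})=\omega_m\delta_{mm'}$. By (5), the functions

$$
U_m=\frac{1+u}{1+2u}f_m,\qquad V_m=-\frac{u}{1+2u}f_m
$$

are the normalized Bogoliubov modes, with frequencies $\omega_m$. The condition $V_m=ZU_m$ of Ref. [2] gives

$$
Z=-\frac u{1+u},\qquad dN\equiv\sum_m\|V_m\|^2=\operatorname{tr}\frac{u^2}{1+2u}. \tag{6}
$$

If $e_k$ is a real orthonormal eigenbasis of $u$ in the range of $Q$, with eigenvalues $u_k$, then the modes in (1) are $\phi_0e_k$ and $\lambda_k=-u_k/(1+u_k)$.

**Smoothness of the kernels. —** We use the Sobolev norms $\|f\|_\sigma=\|(1+h)^{\sigma/2}f\|$. Since $w$ is smooth, $\bar w\le C_\sigma h^{-\sigma}$ for every $\sigma$. Operator monotonicity of the square root in (4) gives

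$$
0\le u\le C_\sigma\sqrt g\;h^{-\sigma}\quad\text{for every }\sigma. \tag{7}
$$

Thus every derivative of $u(x,y)$ is $O(\sqrt g)$.

Suppose that $0\le A\le Q$ and $A\le Nu$. Then $\|A^{1/2}\|\le1$ and $\|h^\sigma A^{1/2}\|\le C_\sigma N$. Interpolation with large $\sigma$ gives $\|h^\sigma A^{1/2}\|\prec1$ for every $\sigma$. Consequently

$$
\partial_x^{\,p}\partial_y^{\,q}A(x,y)\prec1,\qquad \operatorname{tr}(h^\sigma A)\prec1. \tag{8}
$$

This applies to $B=u(1+2u)^{-1}$. Hence $(1+2u)^{-1}=1-2B$ has norm $\prec1$ on every Sobolev space, and $\log\det(1+2u)\prec1$.

By (7), the kernels $u/\sqrt g$ are precompact together with all their derivatives. By (5), they converge as $g\to\infty$ to the unique nonnegative solution of

$$
2u_\infty hu_\infty=\bar w. \tag{9}
$$

Since $dN=\frac12\operatorname{tr}(u-B)$, we get $dN/\sqrt g\to\frac12\operatorname{tr}u_\infty>0$. Therefore $\kappa$ is comparable to $(1+dN)/N$.

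**The condensate. —** For a kernel $A$ write $\gamma_A(x)=\nabla_x\cdot\nabla_yA(x,y)|_{y=x}$, and put $\gamma=\gamma_u$. We require

$$
-\nabla^2\phi_0+\left(V+g\,w*\rho+\frac{\gamma}{2N}\right)\phi_0=\mu\phi_0. \tag{10}
$$

This is the Gross-Pitaevskii equation with an $O(\kappa)$ potential due to zero-point fluctuations. For $V=0$ it is solved by the uniform condensate. Any smooth positive $\phi_0$ solves it for exactly one $V$, up to a constant. We thus prescribe the profile and let the trap depend on $N$ and $g$ accordingly.

Introduce the density fluctuation $\xi(f)=\sum_if(x_i)-N\rho(f)$, and write $(A\xi)(y)=\xi(A(y,\cdot))$. Equation (10) turns (2) into

$$
H=E_B-e_B+K+W-\frac{\xi(\gamma)}{2N}, \tag{11}
$$

where

$$
K=\sum_ih_i,\qquad W=\frac g{2N}(\xi,\bar w\xi),\qquad e_B=\operatorname{tr}(hu)=\rho(\gamma)\le C\sqrt g,
$$

and the Bogoliubov energy is

$$
E_B=N\!\int\!\Big(|\nabla\phi_0|^2+V\rho+\frac g2\rho\,w*\rho\Big)dx-\frac g2w(0)+e_B .
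$$

## III. Eigenstates in particle representation

For any $N$, define the normalized positive state

$$
\Phi\propto e^{-S},\qquad S=\frac1{2N}(\xi,u\xi). \tag{12}
$$

It is a Gaussian superposition of perfect condensates,

$$
|\Phi\rangle\propto\mathbb E\,|\phi_0e^{i\theta}:N\rangle,\qquad 
\theta=\frac1{\sqrt N}\sum_kG_k\sqrt{\frac{-\lambda_k}{1+\lambda_k}}\;e_k, \tag{13}
$$

with independent standard normal variables $G_k$. It therefore uses exactly the same data as (1).

**Theorem 1. —** *Assume (3) and (10). Let $\Psi>0$ be the normalized ground state of $H$, and let $E_0<E_1$ be the two lowest eigenvalues. Then*

$$
\|\Psi-\Phi\|\prec\sqrt\kappa,\qquad E_0-E_B\prec\sqrt\kappa,\qquad E_1-E_0\ge\omega_*-O_\prec(\sqrt\kappa). \tag{14}
$$

Fix $0<\alpha<\varepsilon/100$ and put $\delta=N^\alpha\sqrt\kappa$. As $\alpha$ is arbitrary, it is enough to prove (14) with $\delta$ in place of $\sqrt\kappa$. Fix an integer $s>d/2+3$ and define

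$$
v=\frac{u\xi}N,\qquad z=\|\xi\|_{-s},\qquad b=\|v\|_{s+2},\qquad \mathcal G=\{b\le\delta\}.
$$

For a function of the configuration, $\nabla$ means the gradient in all $N$ positions. We have $z,b\le CN$, $|\nabla z|^2\le CN$ and $|\nabla b|^2\le CN\kappa^2$. Let $\nu$ be the probability measure of the state $\Phi$, and put $\|f\|_*^2=\|f\|_\nu^2+\|\nabla f\|_\nu^2$. Test functions are real.

**The local energy. —** Equation (5) is equivalent to

$$
W=\xi(hv)+N\rho(|\nabla v|^2). \tag{15}
$$

Since $\nabla_iS=\nabla v(x_i)$ and $h_iS=(hv)(x_i)-\gamma(x_i)/N$, it follows that

$$
(K+W)\Phi=\left[e_B+\frac{\xi(\gamma)}N-\xi(|\nabla v|^2)\right]\Phi. \tag{16}
$$

Therefore $\langle f\Phi|H-E_B|f'\Phi\rangle$ equals

$$
\mathcal H(f,f')=\int(\nabla f\cdot\nabla f'+Rff')\,d\nu,\qquad R=\frac{\xi(\gamma)}{2N}-\xi(|\nabla v|^2). \tag{17}
$$

The function $R$ need not be small at strong coupling. We show that it is small as a quadratic form on $\mathcal G$.

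**Integration by parts. —** Let $\eta(y)$ be a function that may also depend on the configuration. Put $Y_i=\nabla\eta(x_i)$ and

$$
c(\eta)=\sum_i\nabla_{x_i}\cdot\nabla_y\eta(y)\big|_{y=x_i},
$$

where $\nabla_{x_i}$ acts only on the configuration. Note that $N\rho(\nabla\eta\cdot\nabla v)=\xi(uh\eta)$. With $\psi=(1+2u)h\eta$, the divergence theorem gives

$$
\int f^2\xi(\psi)\,d\nu=\int\Big\{2f\,Y\cdot\nabla f+f^2\big[c(\eta)-2\xi(\nabla\eta\cdot\nabla v)\big]\Big\}d\nu. \tag{18}
$$

Here $|Y|\le C\sqrt N\|\eta\|_{s+1}$ and $|\xi(\nabla\eta\cdot\nabla v)|\le Czb\|\eta\|_{s+1}$. We use (18) twice, with $f$ supported in $\mathcal G$.

First take $\psi=(1+h)^{-s}\xi$, so that $\xi(\psi)=z^2$. Then $\eta=h^{-1}(1-2B)\psi$, and (8) gives $\|\eta\|_{s+1}\prec z$ and $c(\eta)\prec N$. Hence

$$
\|zf\|_\nu^2\prec\sqrt N\|zf\|_\nu\|\nabla f\|_\nu+N\|f\|_\nu^2+\delta\|zf\|_\nu^2 .
$$

The last term can be absorbed, and

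$$
\|zf\|_\nu^2\prec N\|f\|_*^2. \tag{19}
$$

The same calculation with $u=0$ needs no support condition. It gives the operator inequality $z^2\le CN(K+1)$.

Next take

$$
\eta(y)=\frac1N\,\xi\big(\nabla v\cdot\nabla k(y,\cdot)\big),\qquad k=h^{-1}B.
$$

Since $(1+2u)hk=u$, we have $\xi(\psi)=\xi(|\nabla v|^2)$. Moreover $\|\eta\|_{s+1}\prec zb/N$.

In $c(\eta)$, the derivative falling on the explicit $\xi$ contributes $O_\prec(b)$. The derivative falling on $v$ contributes

$$
\frac1{N^2}\sum_i\xi\big(J(\cdot,x_i)\big),\qquad 
J(x,y)=\sum_{p,q=1}^d\partial_{x^p}\partial_{y^q}u(x,y)\;\partial_{x^p}\partial_{y^q}k(y,x).
$$

Split the sum over $i$ as $N\rho+\xi$. All derivatives of $J$ are $\prec N\kappa$, so the second part is $\prec\kappa z^2/N$. The first part equals $\xi(\gamma_{uhk})/N$, and $uhk=uB=(u-B)/2$. Thus

$$
c(\eta)=\frac{\xi(\gamma)}{2N}+O_\prec\!\left(b+\frac zN+\frac{\kappa z^2}N\right).
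$$

The leading term cancels the first term of $R$. Equation (18) now yields

$$
\int Rf^2d\nu\prec\frac{\delta}{\sqrt N}\|zf\|_\nu\|\nabla f\|_\nu+\delta\|f\|_\nu^2+\frac1N\|zf\|_\nu\|f\|_\nu+\frac{\delta^2}N\|zf\|_\nu^2 .
$$

By (19) and polarization, for $f$ and $f'$ supported in $\mathcal G$,

$$
\int Rff'\,d\nu\prec\delta\,\|f\|_*\|f'\|_*. \tag{20}
$$

**A Poincaré inequality. —** If $f$ is supported in $\mathcal G$ and $\int f\,d\nu=0$, then

$$
\|\nabla f\|_\nu^2\ge\big[\omega_*-O_\prec(\delta)\big]\|f\|_\nu^2. \tag{21}
$$

To prove this we modify $S$ outside $\mathcal G$. Choose a smooth even function $j$ with $j(0)=0$ and $0\le j''\le1$, such that $j''=1$ on $[-\delta,\delta]$ and $j''=0$ outside $[-2\delta,2\delta]$. Put

$$
\tilde S=\sum_{u_k>0}\frac N{u_k}\,j(v_k),\qquad v_k=(e_k,v)=\frac{u_k}N\xi(e_k).
$$

Then $\tilde S=S$ on $\mathcal G$. It suffices to bound the gap of

$$
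\tilde L=\sum_i\tilde L_i,\qquad \tilde L_i=h_i+2\nabla_i\tilde S\cdot\nabla_i,
$$

in the measure $\tilde\nu$ with density proportional to $e^{-2\tilde S}$.

We have $|j'(v_k)|\le C\min(\delta,u_k)\|e_k\|_s$. By (8), everywhere in configuration space,

$$
|\nabla_i\tilde S|\le C\delta\operatorname{tr}\Big[(1+h)^s\frac u{u+\delta}\Big]\prec\delta .
$$

The conditional density of $x_i$ is therefore $[1+O_\prec(\delta)]\rho$. Comparison of Rayleigh quotients shows that $\tilde L_i$ has gap at least $\omega_*-O_\prec(\delta)$, so

$$
\int(\tilde L_if)^2d\tilde\nu\ge\big[\omega_*-O_\prec(\delta)\big]\int|\nabla_if|^2d\tilde\nu .
$$

For $i\ne l$, integration by parts gives

$$
\int\tilde L_if\,\tilde L_lf\,d\tilde\nu=\int\big(|\nabla_i\nabla_lf|^2+2\nabla_if\cdot\nabla_i\nabla_l\tilde S\cdot\nabla_lf\big)d\tilde\nu .
$$

Put $r_{ki}=\nabla e_k(x_i)\cdot\nabla_if$. The last term of the integrand, summed over $i\neq l$, is

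$$
\frac2N\sum_ku_kj''(v_k)\Big[\Big(\sum_ir_{ki}\Big)^2-\sum_ir_{ki}^2\Big]\ge-\frac{2\max\gamma}N|\nabla f|^2\ge-C\kappa|\nabla f|^2 .
$$

Hence $\tilde L^2\ge[\omega_*-O_\prec(\delta)]\tilde L$, which proves (21).

**Localization. —** We next show that the relevant states live in $\mathcal G$. Interpolation between $\|v\|_1$ and $\|v\|_\sigma\le C_\sigma N$, with $\sigma$ large, gives $b\prec\|v\|_1+1/N$. By (15), $N\rho(|\nabla v|^2)\le W+zb$. Hence, as quadratic forms,

$$
Nb^2\prec W+z^2/N+1\le C(K+W+1). \tag{22}
$$

Let $\Xi$ be either $\Phi$ or a real normalized eigenfunction of $H$ with eigenvalue at most $E_B+\omega_*$. By (11) and (16), $(K+W)\Xi=\mathcal E\,\Xi$ with a function

$$
\mathcal E\le CN\kappa+Czb^2 .
$$

The second term is needed only for $\Phi$. For any real Lipschitz function $\zeta$,

$$
\langle\zeta\Xi|K+W|\zeta\Xi\rangle=\big\langle\mathcal E\zeta^2+|\nabla\zeta|^2\big\rangle_\Xi. \tag{23}
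$$

Take $\zeta=b^p$. Then (22) gives

$$
\langle b^{2p+2}\rangle_\Xi\prec\kappa\langle b^{2p}\rangle_\Xi+p^2\kappa^2\langle b^{2p-2}\rangle_\Xi+N^{-1}\langle zb^{2p+2}\rangle_\Xi ,
$$

where the last term again occurs only for $\Phi$.

For independent atoms distributed with density $\rho$, the mean of $z$ is $O(\sqrt N)$, and moving one atom changes $z$ by $O(1)$. Jensen's inequality bounds the mean of $e^{-2S}$ below by $e^{-\operatorname{tr}u}$. McDiarmid's inequality therefore gives

$$
\nu\big(z>N^{1-\varepsilon/4}\big)\le\exp\big(CN^{1-\varepsilon}-cN^{1-\varepsilon/2}\big).
$$

So the last term can be absorbed, up to a negligible error. By induction, $\langle b^{2p}\rangle_\Xi\prec\kappa^p$ for every $p$, and the event $b>\delta/2$ has negligible probability.

Let $\chi$ be a cutoff in $b/\delta$, equal to one for $b\le\delta/2$ and to zero for $b\ge\delta$. The functions $\nabla\chi$, $\nabla S$, $\mathcal E$ and $R$ are bounded by powers of $N$. Equation (23) with $\zeta=1-\chi$ shows that $\|(1-\chi)\Xi/\Phi\|_*$ is negligible. We may thus insert or remove $\chi$ in (17) at negligible cost.

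**Proof of Theorem 1. —** The trial state $\chi\Phi$ and (20) give $E_0\le E_B+O_\prec(\delta)$. In particular, the localization applies to $\Psi$. Equation (20), applied to $\chi\Psi/\Phi$, then gives $E_0\ge E_B-O_\prec(\delta)$.

Let $\Xi$ be an eigenfunction with eigenvalue $E_B+E$, where $E\le\omega_*$. Put $f=\chi(\Xi/\Phi-c_0)$, with $c_0$ chosen so that $\int f\,d\nu=0$. Up to negligible errors,

$$
c_0=\langle\Phi|\Xi\rangle,\qquad \|f\|_\nu^2=1-c_0^2 .
$$

Testing the eigenvalue equation with $f$ gives $\mathcal H(f,f)=E\|f\|_\nu^2-c_0\mathcal H(\chi,f)$, up to a negligible multiple of $\|f\|_*$. By (20),

$$
\|\nabla f\|_\nu^2\le E\|f\|_\nu^2+O_\prec(\delta)\big(\|f\|_*+\|f\|_*^2\big). \tag{24}
$$

For $\Xi=\Psi$ we have $E\prec\delta$, so (21) and (24) imply $\|f\|_*\prec\delta$. Both $\Psi$ and $\Phi$ are positive, and therefore

$$
\|\Psi/\Phi-1\|_*\prec\delta. \tag{25}
$$

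An eigenfunction orthogonal to $\Psi$ has $c_0\prec\delta$. For it, (21) and (24) give $E\ge\omega_*-O_\prec(\delta)$. ∎

Equation (11) also gives $\langle K+W\rangle_\Psi\le CN\kappa$. Since $K\ge\omega_*\sum_iQ_i$, the exact depleted fraction is $O(\kappa)$.

If $g\le N^{1-\varepsilon}$, the term $\gamma/2N$ may be dropped from (10). By (19), this changes $R$ by a form of size $\prec\sqrt{g/N}$. The same proof then gives (14) with $\sqrt\kappa$ replaced by $(1+\sqrt g)/\sqrt N$.

**Excited states. —** Fix occupation numbers $n_m$ for a fixed number of the lowest Bogoliubov modes. With the monic Hermite polynomials $\mathrm{He}_n$ of unit variance, define

$$
\Phi_{\mathbf n}=p_{\mathbf n}\Phi,\qquad p_{\mathbf n}=\prod_m\frac{\mathrm{He}_{n_m}(y_m)}{\sqrt{n_m!}},\qquad y_m=\frac{\xi(f_m)}{\sqrt N}. \tag{26}
$$

**Theorem 2. —** *Under the assumptions of Theorem 1, the states (26) are orthonormal up to $O_\prec(\sqrt\kappa)$, and $\Psi_{\mathbf n}=p_{\mathbf n}\Psi$ satisfies*

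$$
\|\Psi_{\mathbf n}-\Phi_{\mathbf n}\|+\Big\|\Big(H-E_0-\sum_mn_m\omega_m\Big)\Psi_{\mathbf n}\Big\|\prec\sqrt\kappa .
$$

*In particular, $H$ has an eigenvalue within $O_\prec(\sqrt\kappa)$ of $E_0+\sum_mn_m\omega_m$.*

*Proof.* The $\omega_m^2$ are the eigenvalues of $h^2+2gh^{1/2}\bar wh^{1/2}$, which lies between $h^2$ and $h^2+C_\sigma gh^{-\sigma}$. Apply the min-max principle to eigenfunctions of $h$ with eigenvalues in $[N^a,2N^a]$. This gives $\omega_*\le\omega_m\prec1$ for fixed $m$. The equation $hf_m=\omega_m(1-2B)f_m$ then shows that all derivatives of $f_m$ are $\prec1$.

For $\Xi=\Phi$ or $\Psi$, apply (19) to $\chi z^p\,\Xi/\Phi$. By (20) and (23), the square of its $*$-norm is at most $C\langle z^{2p}+p^2Nz^{2p-2}\rangle_\Xi$, up to a negligible error. Induction gives $\langle z^{2p}\rangle_\Xi\prec N^p$. As in the localization above, we may restrict to $b\le\delta$ and $z\le N^{1/2+\alpha}$ at negligible cost, also in terms containing $\nabla\Psi$.

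Let $L=K+2\nabla S\cdot\nabla$. We have the exact identities

$$
Ly_m=\omega_my_m+\frac2{\sqrt N}\xi(\nabla f_m\cdot\nabla v),\qquad 
\nabla y_m\cdot\nabla y_{m'}=\omega_m\delta_{mm'}+\frac1N\xi(\nabla f_m\cdot\nabla f_{m'}).
$$

On the restricted set they give

$$
Lp_{\mathbf n}=\Big(\sum_mn_m\omega_m\Big)p_{\mathbf n}+O(N^{C\alpha}\sqrt\kappa).
$$

Since $\int Lp_{\mathbf n}\,d\nu=0$, every nonconstant Hermite product has mean $\prec\sqrt\kappa$. Expanding $p_{\mathbf n}p_{\mathbf n'}$ in such products proves approximate orthonormality. Finally, with $F=\Psi/\Phi$,

$$
(H-E_0)\,p_{\mathbf n}\Psi=\Phi\,\big(F\,Lp_{\mathbf n}-2\nabla p_{\mathbf n}\cdot\nabla F\big),
$$

and both estimates follow from (25). ∎

## IV. Breakdown of the pair-correlated state

Let $\Theta$ be the centered Gaussian field with covariance $u_\infty/2$, and define

$$
G(\tau)=\mathbb E\cos\Big[\frac\tau3\rho(\Theta^3)\Big],\qquad G(\infty)=0. \tag{27}
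$$

We call the interaction *generic* if $\rho(\psi^3)\ne0$ for some $\psi=\bar w\psi'$ with $\psi'$ smooth. This holds, for example, whenever all Fourier coefficients of $w$ are positive.

By (9), such a $\psi$ lies in the range of $u_\infty$. Hence $\Theta=\Theta'+t\psi$, where $t$ is a nondegenerate normal variable independent of $\Theta'$. Both $\rho(\Theta^3)$ and $\rho(\psi\Theta^2)$ are polynomials in $t$ with leading coefficient $\rho(\psi^3)$, so both have probability densities. In particular, $|G(\tau)|<1$ for $\tau>0$, and $G(\tau)\to0$ as $\tau\to\infty$.

**Theorem 3. —** *Assume (3) and (10), with a generic interaction. Let $N\to\infty$ with*

$$
\tau_N\equiv g^{3/4}N^{-1/2}\to\tau\in[0,\infty].
$$

*Let $p_{\rm odd}$ be the probability, in the exact ground state, that the number of atoms outside $\phi_0$ is odd. Then, with $N$ even in the first formula,*

$$
\langle0_b:N|\Psi\rangle\to G(\tau),\qquad p_{\rm odd}\to\frac{1-G(2\tau)}2. \tag{28}
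$$

For large $g$, $\tau_N^2$ is asymptotically proportional to $dN^3/N$. Thus (1) converges to the ground state **if and only if $dN=o(N^{1/3})$**.

Another choice of $Z$ cannot remove this threshold. Any state with only even numbers of atoms outside $\phi_0$ has squared overlap at most $1-p_{\rm odd}$ with $\Psi$. This also covers the squeezed vacuum used in [7,8].

The exponent has a simple interpretation. The phase fluctuates by $\theta^2\sim dN/N$, and the conjugate atom numbers by $1/\theta$. Replacing $e^{i\theta}$ by $1+i\theta$ shifts these numbers by $N\theta^2$. The shift exceeds the fluctuation once $dN^3>N$. We now give the proof, in which Theorem 1 lets us replace $\Psi$ by $\Phi$.

**Gaussian integrals. —** Let $\theta$ and $\theta'$ be independent copies of the field in (13). Then

$$
D=\theta-\theta',\qquad \Sigma=(\theta+\theta')/2
$$

are independent, with covariances $2u/N$ and $u/2N$. Call the fields *small* if $\|\theta\|_\infty,\|\theta'\|_\infty\le\delta$. Since $\mathbb E\|\theta\|_s^2\le C\kappa$, Gaussian concentration bounds the probability of failure by $Ce^{-cN^{2\alpha}}$.

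Suppose that $|I(\theta,\theta')|\le1$ always, and that uniformly for small fields

$$
I=\exp\big[-\mathcal A+i\mathcal P+o(1)+O(N^{-c}\mathcal A)\big]. \tag{29}
$$

Here $\mathcal P$ is real, and $\mathcal A\ge0$ is a quadratic form with $\log\mathbb Ee^{-\mathcal A}\prec1$. Then

$$
\mathbb EI=\mathbb Ee^{-\mathcal A+i\mathcal P}+o\big(\mathbb Ee^{-\mathcal A}\big). \tag{30}
$$

Indeed, large fields and fields with $\mathcal A>N^{c/2}$ contribute at most $Ce^{-N^{c'}}$ to either expectation, for some $c'>0$. On the remaining set the error in the exponent tends to zero.

The squared norm of the right-hand side of (13) is $\mathbb E[\rho(e^{iD})^N]$. Here $\mathcal A=N\|D\|^2/2$ and $\mathcal P=0$, so the squared norm is

$$
[1+o(1)]\det(1+2u)^{-1/2}. \tag{31}
$$

**Finite $\tau$: parity. —** In this case $\kappa\le CN^{-2/3}$. The parity of the depletion is $\Pi^{\otimes N}$, with $\Pi=P-Q$. After the change $\theta'\to-\theta'$, its one-body matrix element is

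$$
2\rho(e^{i\theta})\rho(e^{i\theta'})-\rho(e^{2i\Sigma})=1-\tfrac12\|D\|^2+\tfrac{2i}3\rho(\Sigma^3)+O(\delta\|D\|^2+\delta^4).
$$

Since $N\delta^4\to0$, its $N$th power satisfies (29). By (30) and (31),

$$
\langle\Phi|\Pi^{\otimes N}|\Phi\rangle=\mathbb E\exp\big[\tfrac{2i}3N\rho(\Sigma^3)\big]+o(1).
$$

By (7) and (9), $N\rho(\Sigma^3)$ converges in law to $\tau\rho(\Theta^3)$. This proves the second limit in (28).

**Finite $\tau$: overlap. —** Put $p_0=\langle0_b:N|\phi_0:N\rangle$. Then

$$
\langle0_b:N|\phi_0e^{i\theta}:N\rangle=p_0\,q^{N/2},\qquad q=\rho(e^{i\theta})^2+(Qe^{i\theta},ZQe^{i\theta}),
$$

where the pairing is bilinear and $|q|\le1$. With $X=(1+u)^{-1}$, Taylor expansion gives

$$
q=1-(\theta,X\theta)+\tfrac{2i}3\rho(\theta^3)-i(X\theta,\theta^2)+O(\delta^4).
$$

Take $\mathcal A=N(\theta,X\theta)/2$ and $\mathcal P=N\rho(\theta^3)/3$. We have $N|(X\theta,\theta^2)|\le C\sqrt N\delta^2\sqrt{\mathcal A}$, so (29) holds for $I=q^{N/2}$. Also

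$$
\mathbb Ee^{-\mathcal A}=\det(1+u)^{1/2}\det(1+2u)^{-1/2}. \tag{32}
$$

Under the weight $e^{-\mathcal A}$, the covariance of $\theta$ becomes $(u+B)/2N$. Thus $\theta$ is distributed as $\Sigma$ plus an independent field whose size is $\prec N^{-1/2}$ by (8). The added field changes $\mathcal P$ by $O_\prec(\sqrt N\kappa)$ in mean, which tends to zero.

It remains to find $p_0$. The squared norm of $e^{t\hat d^\dagger/2}|0\rangle$ is $(1-t^2)^{-1/2}\det(1-t^2Z^2)^{-1/2}$. Put $n=N/2$ and $\beta_n=4^{-n}\binom{2n}n$. Comparing coefficients of $t^{2n}$, we find

$$
p_0^{-2}=\det(1-Z^2)^{-1/2}\;\mathbb E\big[\beta_{n-\ell}/\beta_n;\ \ell\le n\big].
$$

Here $\ell$ is a random integer with generating function $\det[(1-Z^2)/(1-tZ^2)]^{1/2}$ and mean $dN/2$. The ratio $\beta_{n-\ell}/\beta_n$ is $1+O(\ell/n)$ for $\ell\le n/2$, and is at most $C\sqrt N$ otherwise. By Markov's inequality the expectation is $1+O(\sqrt N\kappa)$. Hence

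$$
p_0=[1+o(1)]\det(1+2u)^{1/4}\det(1+u)^{-1/2}. \tag{33}
$$

The determinants from (31)–(33) cancel in the normalized overlap. What remains is $\mathbb E\exp[\frac i3N\rho(\Sigma^3)]+o(1)$, which tends to $G(\tau)$.

**Infinite $\tau$. —** We must show that $\langle\Xi|\Psi\rangle\to0$ for $\Xi=\Pi^{\otimes N}\Psi$ and for $\Xi=|0_b:N\rangle$. Take $\psi=\bar w\psi'$ as in the definition of a generic interaction, and regard it as a multiplication operator. By the Cauchy-Schwarz inequality,

$$
\|\xi(\psi)\Psi\|^2\le C\frac Ng\langle W\rangle_\Psi\le\frac{CN}{\sqrt g}. \tag{34}
$$

For the first state put $A=-\Pi\psi\Pi$. For the second put $A=P\psi Q+Q\psi P$. Since $\rho(\psi)=0$, we have $\psi-A=r\,Q\psi Q$, with $r=2$ and $r=1$ respectively. In both cases $\hat A=\sum_iA_i$ satisfies

$$
\|\hat A\,\Xi\|^2\le CN/\sqrt g. \tag{35}
$$

For the first state this is (34). For the second, (1) gives $\hat a_0^\dagger\hat a_k\Xi=\lambda_k\hat a_k^\dagger\hat a_0\Xi$. Taking norms,

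$$
(1-\lambda_k^2)\|\hat a_k^\dagger\hat a_0\Xi\|^2=\langle\hat a_0^\dagger\hat a_0-\hat a_k^\dagger\hat a_k\rangle_\Xi\le N .
$$

The vectors $\hat a_k^\dagger\hat a_0\Xi$ are mutually orthogonal, because they have odd occupation in different modes $k>0$. Therefore

$$
\|\hat A\,\Xi\|^2\le N\sum_k(e_k,\psi)^2\frac{1+\lambda_k}{1-\lambda_k}=N\big(\psi,(1+2u)^{-1}\psi\big).
$$

By (5) and (7),

$$
(1+2u)^{-1}\psi=\frac1{2g}\big[h(1+2u)\psi'-(1+2u)^{-1}h\psi'\big]
$$

has norm $O(g^{-1/2})$. This proves (35).

Define the one-body unitary $T_t=e^{-itA/\sqrt g}e^{it\psi/\sqrt g}$. For bounded $t$, (34) and (35) imply

$$
\langle\Xi|T_t^{\otimes N}|\Psi\rangle=\langle\Xi|\Psi\rangle+O(1/\tau_N). \tag{36}
$$

We show that the vectors $T_t^{\otimes N}\Phi$ become nearly orthogonal for widely separated $t$. The Baker-Campbell-Hausdorff formula gives

$$
T_{t'}^\dagger T_t=\exp\Big[\frac{ir(t-t')}{\sqrt g}Q\psi Q+\frac Mg+O(g^{-3/2})\Big],
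$$

where $M$ is bounded, real and antisymmetric. Thus $I=\langle e^{i\theta'}|T_{t'}^\dagger T_t|e^{i\theta}\rangle^N$ satisfies (29), with $\mathcal A=N\|D\|^2/2$ and

$$
\mathcal P=r(t-t')\frac N{\sqrt g}\rho(\psi\Sigma^2)-\frac{2N}g(M1,\Sigma).
$$

The errors in the exponent are $O[(\delta+g^{-1/2})\mathcal A]$ and

$$
O\big(N\delta^3/\sqrt g+N\delta^2/g+Ng^{-3/2}\big)=o(1).
$$

The second term of $\mathcal P$ has standard deviation $O(1/\tau_N)$. Hence (30) gives

$$
\langle T_{t'}^{\otimes N}\Phi|T_t^{\otimes N}\Phi\rangle\to\mathbb E\,e^{ir(t-t')\rho(\psi\Theta^2)} .
$$

Average (36) over $0\le t\le t_0$ and apply the Cauchy-Schwarz inequality. We obtain

$$
\limsup_{N\to\infty}|\langle\Xi|\Psi\rangle|^2\le\mathbb E\Big|\frac1{t_0}\int_0^{t_0}e^{irt\rho(\psi\Theta^2)}dt\Big|^2 .
$$

Since $\rho(\psi\Theta^2)\neq0$ almost surely, the right-hand side tends to zero as $t_0\to\infty$. This completes the proof of Theorem 3. ∎

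## V. Condensate on a ring

Take $d=1$, $V=0$ and $w=\sum_k\hat w_ke^{ikx}$. Then (12) reads

$$
\Phi\propto\exp\Big[-\frac1{2N}\sum_{k\ne0}u_k\Big|\sum_ie^{ikx_i}\Big|^2\Big],\qquad 
u_k=\frac12\Big(\sqrt{1+2g\hat w_k/k^2}-1\Big).
$$

The Fourier coefficients of $\Theta$ have variances $c_k=\mathbb E|\Theta_k|^2=\sqrt{\hat w_k}/(2\sqrt2|k|)$.

For $w=2\cos x+2\cos2x$ we have $\rho(\Theta^3)=6\operatorname{Re}(\Theta_1^2\Theta_2^*)$. Averaging over $\Theta_2$ gives $G(\tau)=\mathbb E\exp(-\tau^2c_2|\Theta_1|^4)$. The variable $|\Theta_1|^2$ is exponential with mean $c_1$, and $dN/\sqrt g\to3/(2\sqrt2)$. Therefore

$$
\langle0_b:N|\Psi\rangle=\int_0^\infty\exp\Big(-y-\frac{dN^3}{54N}\,y^2\Big)dy+o(1).
$$

For the unscaled interaction, $g=N$, the depleted fraction is $O(N^{-1/2})$. Nevertheless the state (1) becomes orthogonal to the ground state, and $p_{\rm odd}\to1/2$. In the same limit, $\|\Psi-\Phi\|\le N^{-1/4+o(1)}$.

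The interaction $w=2\cos x$ is not generic, because $\rho(\Theta^3)$ vanishes identically. The argument for finite $\tau$ then gives limiting overlap one. The cubic average of the phase also vanishes in a symmetric double well, but not in a triple well. This suggests an explanation of the contrast between these two examples in Ref. [2], although we have not proved lattice versions of the theorems.

## VI. Conclusion

The Bogoliubov modes determine the $N$-particle ground state far beyond the regime of bounded depletion. The Gaussian superposition (13) converges in norm for $dN\lesssim N^{1-\varepsilon}$, and the Bogoliubov energy remains correct up to a vanishing error. For generic interactions the pair-correlated state converges only for $dN=o(N^{1/3})$. At that scale a cubic average of the phase sets both its overlap with the ground state and the probability of odd depletion.

Our proofs require a fixed periodic box, a nodeless condensate and a smooth interaction of positive type. They do not cover contact interactions or the edge of a harmonically trapped cloud. We have also not shown that the states (26) exhaust the low-lying spectrum.

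## References

[1] C. W. Gardiner, Phys. Rev. A **56**, 1414 (1997); Y. Castin and R. Dum, Phys. Rev. A **57**, 3008 (1998).

[2] J. Dziarmaga and K. Sacha, Phys. Rev. A **67**, 033608 (2003), arXiv:cond-mat/0210258.

[3] A. J. Leggett, Rev. Mod. Phys. **73**, 307 (2001).

[4] Z. Jiang, A. B. Tacla, and C. M. Caves, arXiv:1706.01547.

[5] J. Dziarmaga and K. Sacha, *N-particle Bogoliubov vacuum state*, arXiv:cond-mat/0511580.

[6] R. Seiringer, Commun. Math. Phys. **306**, 565 (2011); P. Grech and R. Seiringer, Commun. Math. Phys. **322**, 559 (2013).

[7] M. Lewin, P. T. Nam, S. Serfaty, and J. P. Solovej, Commun. Pure Appl. Math. **68**, 413 (2015).

[8] L. Boßmann, S. Petrat, and R. Seiringer, Forum Math. Sigma **9**, e28 (2021), arXiv:2006.09825.

[9] C. Boccato, C. Brennecke, S. Cenatiempo, and B. Schlein, Acta Math. **222**, 219 (2019).

[10] J. Dereziński and M. Napiórkowski, Ann. Henri Poincaré **15**, 2409 (2014), arXiv:1305.3641.

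[11] A. Bijl, Physica **7**, 869 (1940); R. Jastrow, Phys. Rev. **98**, 1479 (1955); N. N. Bogoliubov and D. N. Zubarev, Zh. Eksp. Teor. Fiz. **28**, 129 (1955).

[12] R. P. Feynman, Phys. Rev. **94**, 262 (1954).

[13] I. Danshita and P. Naidon, arXiv:0809.1486.

[14] See, e.g., G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, and B. Schlein, arXiv:2603.13084.

[15] M. Ledoux, in *Séminaire de Probabilités XXXV*, Lecture Notes in Math. **1755**, 167 (2001); A. Guillin, W. Liu, L. Wu, and C. Zhang, arXiv:1909.07051; S. Wang, arXiv:2408.03283.
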